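\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\numberwithin{equation}{section}

\DeclareMathOperator{\ccd}{cd}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
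\newcommand{\bN}{\mathbf N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\boh}{\mathbf h}
\newcommand{\caU}{\mathcal U}
\newcommand{\caF}{\mathcal F}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\hq}{/\!\!/}

\begin{document}
\title{Lie algebras and Hopf algebras of finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cohomological dimension of a Lie algebra of subexponential growth equals its dimension (cf.\ Thm.~A). Neither a grading nor a finiteness condition is needed. We also show that a connected graded cocommutative Hopf algebra of finite type and finite depth over a prime field grows either polynomially or at least exponentially (cf.\ Thm.~C). Hence, for every prime $p$, this alternative holds for the mod $p$ loop space homology of a simply connected finite complex (cf.\ Cor.~D).
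\end{abstract}

\maketitle

\section{Introduction}

Homological finiteness conditions often leave no room between very slow and exponential growth. For instance, the rational homotopy Lie algebra of a simply connected finite complex is either finite-dimensional or grows exponentially (cf.\ \cite{fht:ihes}). Looking for an analogue of M.~Gromov's theorem on groups of polynomial growth, Th.~Weigel proved that an $\N$-graded Lie algebra of type FP, generated in degree $1$ and of entropy at most $1$, is finite-dimensional (cf.\ \cite[Thm.~A]{weigel}). In characteristic different from $2$, a theorem of Y.~F\'elix, S.~Halperin and J.-C.~Thomas gives this conclusion for all $\N$-graded Lie algebras and superalgebras of finite type which have finite cohomological dimension and entropy at most $1$ (cf.\ \cite{fht:gldim}).

This paper extends these results in two directions. The first is to dispense with the grading. Let $\bL$ be a Lie algebra over a field $\F$, generated by a finite-dimensional subspace $V$, and let $\bL^{(n)}$ be the span of the commutators of length at most $n$ in $V$. Define the {\it entropy} by
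\begin{equation}
\boh(\bL,V)=\textstyle\limsup_{n\to\infty}\sqrt[n]{\dim(\bL^{(n)}/\bL^{(n-1)})}.
\end{equation}
Then $\bL$ has {\it subexponential growth} if $\boh(\bL,V)\leq1$, and {\it exponential growth} otherwise. This does not depend on $V$. If $\bL$ is graded and generated by $V=\bL_1$, one recovers the entropy used in \cite{weigel}. We write $\ccd(\bL)$ and $\hd(\bL)$ for the projective and the flat dimension of the trivial module over the enveloping algebra $\caU(\bL)$. All dimensions are taken in $\N_0\cup\{\infty\}$. Our first result is the following (cf.\ Thm.~\ref{thm:lie}, which covers a larger class).

\begin{thmA}
Let $\bL$ be a Lie algebra over an arbitrary field whose finitely generated subalgebras have subexponential growth. Then $H^i(\bL,\Phi)=0$ for all free $\caU(\bL)$-modules $\Phi$ and all $i<\dim(\bL)$, and
\[
\hd(\bL)=\ccd(\bL)=\dim(\bL).
\]
\end{thmA}

Thus the grading, the generation in degree $1$ and the condition FP$_\infty$ can all be omitted from the finite-dimensionality assertion of Weigel's theorem.

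\begin{corB}
A Lie algebra of finite homological dimension is either finite-dimensional or contains a finitely generated subalgebra of exponential growth.
\end{corB}

The second direction is to keep the grading, but to weaken the homological hypothesis and to go beyond enveloping algebras. By a {\it Hopf algebra} $\bG$ we mean a connected $\N_0$-graded cocommutative Hopf algebra of finite type, with the usual sign rule. Its {\it depth} is the least $m$ for which the graded group $\Ext^m_{\bG}(\F,\bG)$ is non-zero, or $\infty$ if there is no such $m$. Finite cohomological dimension implies finite depth, but not conversely. One has the following (cf.\ \S\ref{ss:dich}).

\begin{thmC}
Let $\bG$ be a Hopf algebra of finite depth over $\F_p$ or over a field of characteristic $0$. Then either $\dim(\bG_{\leq n})$ is bounded by a polynomial in $n$, or there exists $\beta>1$ such that $\dim(\bG_{\leq n})\geq\beta^n$ for all large $n$.
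\end{thmC}

The closest earlier results known to us are again due to F\'elix, Halperin and Thomas. They obtained this alternative with $\beta^{\sqrt n}$ in place of $\beta^n$ (cf.\ \cite{fht:ell2}), and they showed that an infinite-dimensional graded Lie superalgebra of finite depth grows faster than any polynomial (cf.\ \cite{fht:poly}). We use the first of these results in the last step of the proof over $\F_p$. Theorem~C has the following consequence.

\begin{corD}
Let $X$ be a simply connected finite CW complex, and let $p$ be any prime. Then $\sum_{i\leq n}\dim H_i(\Omega X;\F_p)$ is either bounded by a polynomial in $n$, or is at least $\beta^n$ for some $\beta>1$ and all large $n$.
\end{corD}

This had been conjectured, and it was known for $p>\dim(X)$ (cf.\ \cite{fht:ell2} and the discussion in \cite{pp}).

Both proofs compare the growth of a module with the vanishing of its Ext groups with free coefficients. This idea is classical for noetherian filtered algebras (cf.\ \cite{bjork}), and it is applied to graded Lie algebras in \cite{fht:poly}. For Theorem~A we replace the noetherian hypothesis by a dimension count, which produces resolutions that are exact up to a small error (cf.\ Prop.~\ref{prop:approx}). In characteristic $p$ the algebras relevant for Theorem~C are truncated polynomial algebras, which contain no regular sequences. There we construct an element which behaves like a variable in a long range of degrees (cf.\ Lemma~\ref{lem:f}).

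\section{Filtered algebras of subexponential growth}
\label{s:filt}

For an $\N_0$-graded vector space $X$ of finite type we regard $h_X(t)=\sum_n\dim(X_n)t^n$ as a function from $(0,1)$ to $[0,\infty]$. In this section Ext is taken in the category of all modules. We use two standard tools (cf.\ \cite[Lemma~1]{et} together with dimension shifting, and \cite[Chap.~XVII]{ce}).

\begin{fact}
\label{fact:tools}
Let $\Phi$ be a module over a ring.
\begin{itemize}
\item[(a)] Let $M$ be the union of a continuous well-ordered chain of submodules $M_\alpha$ with $M_0=0$. If $\Ext^i(M_{\alpha+1}/M_\alpha,\Phi)=0$ for all $\alpha$, then $\Ext^i(M,\Phi)=0$.
\item[(b)] For a complex $(P_q)_{q\geq0}$ of projective modules there is a natural spectral sequence
$E_2^{a,q}=\Ext^a(H_q(P_\bullet),\Phi)\Rightarrow H^{a+q}(\Hom(P_\bullet,\Phi))$.
The same holds in categories of graded modules.
\end{itemize}
\end{fact}

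\subsection{Small modules over polynomial algebras}
\label{ss:small}
Let $\bS=\F[x_1,x_2,\ldots]$ be a polynomial algebra in at most countably many variables of degrees $w_i\in\N$. Assume that $\sum_it^{w_i}<\infty$ for all $t\in(0,1)$. Then $h_{\bS}(t)=\prod_i(1-t^{w_i})^{-1}$ is finite on $(0,1)$. For $c\in\N_0$ call an $\N_0$-graded $\bS$-module $X$ of finite type {\it $c$-small} if
\begin{equation}
h_X(t)=O\big((1-t)^c\,h_{\bS}(t)\big)\qquad\text{as }t\to1.
\end{equation}
This property passes to shifts, graded subquotients and extensions.

A finitely presented graded module has the form $X=\bS\otimes_{\bR}Y$, where $\bR=\F[x_1,\ldots,x_l]$ and $Y$ is a finitely generated graded $\bR$-module. By flatness, its finitely generated submodules are finitely presented. The quotient $h_X/h_{\bS}=h_Y/h_{\bR}$ lies in $\Z[t]$. If $Y\neq0$, its order of vanishing at $t=1$ is the least height of an associated prime of $Y$ (cf.\ \cite[Chap.~4]{bh}). Hence, if $X$ is finitely presented and $c$-small, then
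\begin{equation}
\mult_c(X)=\lim_{t\to1}\frac{h_X(t)}{(1-t)^ch_{\bS}(t)}
\end{equation}
is a non-negative integer, which vanishes precisely when $X$ is $(c+1)$-small.

\begin{fact}
\label{fact:pure}
If all associated primes of $Y$ have height at most $c$, then $\bS\otimes_{\bR}Y$ has no non-zero $(c+1)$-small graded submodule.
\end{fact}

\begin{proof}
Let $z\neq0$ be homogeneous. Adjoining variables to $\bR$ preserves the hypothesis, so we may assume that $z\in Y$. Then $\bR z$ has an associated prime of height at most $c$, and $\bS z=\bS\otimes_{\bR}\bR z$ is not $(c+1)$-small.
\end{proof}

\begin{prop}
\label{prop:comm}
Let $c\in\N_0$.
\begin{itemize}
\item[(a)] If $X$ is $c$-small and $\Phi$ is free, then $\Ext^i_{\bS}(X,\Phi)=0$ for $i<c$.
\item[(b)] Every graded submodule $N$ of a finitely generated graded free module $E$ contains a finitely generated graded submodule $N'$ such that $N/N'$ is $c$-small.
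\end{itemize}
\end{prop}

\begin{proof}
(a) By Fact~\ref{fact:tools}(a) we may assume that $X=\bS/I$ for a proper homogeneous ideal $I$. By Rees' lemma it suffices to find a regular sequence of length $c$ in $I$. Let $f_1,\ldots,f_r\in I$ be a homogeneous regular sequence with $0\leq r<c$, and choose $\bR$ containing it. The finitely many associated primes $\mathfrak p$ of $\bR/(f_1,\ldots,f_r)$ are homogeneous of height $r$, and the union of the primes $\mathfrak p\bS$ is the set of zero divisors on $\bS/(f_1,\ldots,f_r)$. As $\bS/\mathfrak p\bS$ is not $c$-small, $I\not\subseteq\mathfrak p\bS$. By homogeneous prime avoidance the sequence can be extended inside $I$.

(b) By induction on $c$ we find finitely generated graded modules $N'$, $N''$ such that $N'\subseteq N\subseteq N''\subseteq E$ and $N''/N'$ is $c$-small. For $c=0$ take $0$ and $E$. Given such a pair for $c$, enlarge $N'$ inside $N$ so that $\mult_c(N''/N')$ is minimal. Then $\mult_c((N'+\bS z)/N')=0$ for every homogeneous $z\in N$, i.e., $(N'+\bS z)/N'$ is $(c+1)$-small.

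Write $N''/N'=\bS\otimes_{\bR}Y$, and let $Y'$ be the largest graded submodule of $Y$ whose associated primes all have height greater than $c$. Those of $Y/Y'$ have height at most $c$. By Fact~\ref{fact:pure}, $N/N'$ is contained in $\bS\otimes_{\bR}Y'$, which is finitely generated and $(c+1)$-small. Replacing $N''$ by the preimage of this module yields a pair for $c+1$.
\end{proof}

\subsection{Approximate resolutions}
\label{ss:approx}
Let $\bA$ be an associative algebra with an exhaustive algebra filtration $\F=\caF_0\bA\subseteq\caF_1\bA\subseteq\cdots$ such that $\gr\bA\simeq\bS$, where $\bS$ is as in \S\ref{ss:small}. For a module $M$ with a compatible exhaustive filtration $(\caF_nM)_{n\geq0}$ by finite-dimensional subspaces one has
\begin{equation}
\label{eq:cum}
h_{\gr M}(t)=(1-t)\textstyle\sum_{n\geq0}\dim(\caF_nM)\,t^n.
\end{equation}
Call an arbitrary left $\bA$-module $M$ {\it $c$-small} if, for each $v\in M$, the graded module of $\bA v$ with respect to the filtration $(\caF_n\bA)v$ is $c$-small. By \eqref{eq:cum} this property passes to subquotients. If $M$ is filtered and $\gr M$ is $c$-small, then $M$ is $c$-small, since $(\caF_n\bA)v\subseteq\caF_{n+a}M$ for $v\in\caF_aM$.

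\begin{prop}
\label{prop:approx}
Let $M=\bA v$ be $c$-small. There is a complex $(P_q,\partial_q)_{q\geq0}$ of finitely generated filtered free modules and filtration preserving maps such that $H_0(P_\bullet)$ maps onto $M$, and such that $H_q(\gr P_\bullet)$ and $H_q(P_\bullet)$ are $c$-small for all $q\geq0$.
\end{prop}

\begin{proof}
Filter $M$ by $(\caF_n\bA)v$. Put $P_0=\bA$, and let $\partial_0\colon P_0\to M$ be the augmentation sending $1$ to $v$. Once $\partial_q$ is defined, give $K_q=\ker(\partial_q)$ the induced filtration, and put $Z_q=\ker(\gr\partial_q)\supseteq\gr K_q$. We arrange inductively that $Z_q/\gr K_q$ is $c$-small. For $q=0$ this module is zero.

By Proposition~\ref{prop:comm}(b), there is a finitely generated graded submodule $B_q\subseteq\gr K_q$ such that $\gr K_q/B_q$ is $c$-small. Lifting homogeneous generators of $B_q$ to $K_q$, we obtain $\partial_{q+1}\colon P_{q+1}\to K_q$ such that $\gr\partial_{q+1}$ has image $B_q$. Since $\partial_{q+1}$ maps $\caF_nP_{q+1}$ into $\caF_nK_q$,
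\[
\dim(\caF_nP_{q+1})\leq\dim(\caF_nK_{q+1})+\dim(\caF_nK_q).
\]
On the other hand, $h_{\gr P_{q+1}}=h_{Z_{q+1}}+h_{B_q}$. All series converge on $(0,1)$, so \eqref{eq:cum} gives
\begin{equation}
h_{Z_{q+1}}(t)-h_{\gr K_{q+1}}(t)\leq h_{\gr K_q}(t)-h_{B_q}(t).
\end{equation}
Hence $Z_{q+1}/\gr K_{q+1}$ is $c$-small, and the construction continues.

It follows that every $Z_q/B_q$ is $c$-small. For $q\geq1$ this module is $H_q(\gr P_\bullet)$, while $H_0(\gr P_\bullet)$ is an extension of $\gr M$ by $Z_0/B_0$. Finally, the graded module of $H_q(P_\bullet)$ for the induced filtration is a subquotient of $H_q(\gr P_\bullet)$. Thus $H_q(P_\bullet)$ is $c$-small as well.
\end{proof}

\begin{thm}
\label{thm:van}
Let $M$ be a $c$-small $\bA$-module, and let $\Phi$ be a free $\bA$-module. Then $\Ext^i_{\bA}(M,\Phi)=0$ for all $i<c$.
\end{thm}

\begin{proof}
Let $i<c$, and suppose that the assertion holds in degrees less than $i$ for all $c$-small modules. By Fact~\ref{fact:tools}(a) we may assume that $M$ is cyclic. Choose $P_\bullet$ as in Proposition~\ref{prop:approx}, and filter $\Phi$ as a direct sum of copies of $\bA$.

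By Proposition~\ref{prop:comm}(a) and Fact~\ref{fact:tools}(b), $H^i(\Hom_{\bS}(\gr P_\bullet,\gr\Phi))=0$. As $P_q$ is finitely generated and filtered free, the natural filtration of $\Hom_{\bA}(P_q,\Phi)$ is exhaustive and bounded below, and its graded space is $\Hom_{\bS}(\gr P_q,\gr\Phi)$. Therefore $H^i(\Hom_{\bA}(P_\bullet,\Phi))=0$.

In the spectral sequence for $P_\bullet$ one has $E_2^{a,q}=0$ for $a<i$, by induction. Hence $\Ext^i_{\bA}(H_0(P_\bullet),\Phi)=E_2^{i,0}=E_\infty^{i,0}=0$. The kernel $N$ of $H_0(P_\bullet)\to M$ is $c$-small, so $\Ext_{\bA}^{i-1}(N,\Phi)=0$. The long exact sequence now gives $\Ext^i_{\bA}(M,\Phi)=0$.
\end{proof}

\section{Lie algebras of subexponential growth}

\subsection{A filtration of the enveloping algebra}
M.K.~Smith showed that subexponential growth passes from $\bL$ to $\caU(\bL)$ (cf.\ \cite{smith}). We need a variant in which the associated graded algebra is commutative.

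\begin{prop}
\label{prop:pbw}
Let $0=\bL^{(0)}\subseteq\bL^{(1)}\subseteq\cdots$ be an exhaustive filtration of a Lie algebra $\bL$ with $[\bL^{(a)},\bL^{(b)}]\subseteq\bL^{(a+b)}$. Assume that $\lambda(t)=\sum_n\dim(\bL^{(n)}/\bL^{(n-1)})t^n$ is finite on $(0,1)$. Filter $\bA=\caU(\bL)$ by giving the elements of $\bL^{(n)}$ weight at most $n+1$. Then $\bA$ is as in \S\ref{ss:approx}, and for all $r,c\in\N_0$ with $c\leq\dim(\bL)$ one has
\begin{equation}
\label{eq:dom}
(1+\lambda(t))^r=O\big((1-t)^ch_{\bS}(t)\big)\qquad\text{as }t\to1.
\end{equation}
\end{prop}

\begin{proof}
The bracket of elements of weights $a+1$ and $b+1$ has weight at most $a+b+1$. By the Poincar\'e--Birkhoff--Witt theorem, $\bS=\gr\bA$ is therefore a polynomial algebra with $\sum_it^{w_i}=t\lambda(t)$. Use $(1-t^w)^{-1}\geq w^{-1}(1-t)^{-1}$ for the first $c$ factors of $h_{\bS}$, and $(1-t^w)^{-1}\geq\exp(t^w)$ for the others. This gives
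\[
(1-t)^ch_{\bS}(t)\geq(w_1\cdots w_c)^{-1}\exp(t\lambda(t)-c),
\]
and \eqref{eq:dom} follows.
\end{proof}

\subsection{Subexponentially amenable Lie algebras}
Following L.~Bartholdi (cf.\ \cite{bartholdi}), call a Lie algebra {\it subexponentially amenable} if it lies in the smallest class which contains the Lie algebras of subexponential growth and is closed under subalgebras, quotients, extensions and directed unions. This class contains finitely generated Lie algebras of exponential growth (cf.\ loc.\ cit.), so the next result is stronger than Theorem~A.

\begin{thm}
\label{thm:lie}
Let $\bL$ be subexponentially amenable. Then
\begin{equation}
\label{eq:star}
H^i(\bL,\Phi)=0\quad\text{for all free $\caU(\bL)$-modules $\Phi$ and all $i<\dim(\bL)$},
\end{equation}
and $\hd(\bL)=\ccd(\bL)=\dim(\bL)$.
\end{thm}

\begin{proof}
Recall that a free $\caU(\bL)$-module is free over $\caU(\bK)$ for every subalgebra $\bK$. We first establish \eqref{eq:star} in three cases.

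\noindent{\bf Case 1:} $\bL$ is finitely generated of subexponential growth. By \eqref{eq:dom} with $r=0$, the trivial module is $c$-small for every integer $0\leq c\leq\dim(\bL)$. Hence Theorem~\ref{thm:van} applies.

\noindent{\bf Case 2:} $\bL$ is a directed union of subalgebras $\bK_\alpha$ satisfying \eqref{eq:star}. Since $\F=\varinjlim\caU(\bL)\otimes_{\caU(\bK_\alpha)}\F$, there is a spectral sequence $\varprojlim{}^{a}H^q(\bK_\alpha,\Phi)\Rightarrow H^{a+q}(\bL,\Phi)$ (cf.\ \cite[\S4]{jensen}). Given $i<\dim(\bL)$, we may assume that $\dim(\bK_\alpha)>i$ for all $\alpha$. Then all terms with $q\leq i$ vanish.

\noindent{\bf Case 3:} $\bL$ has an ideal $\bK$ such that $\bK$ and $\bL/\bK$ satisfy \eqref{eq:star}. We use the Hochschild--Serre spectral sequence. If $\dim(\bK)=\infty$, it is zero. If $\dim(\bK)=n<\infty$, then $H^q(\bK,\Phi)=0$ for $q\neq n$, and $H^n(\bK,\Phi)$ is the module of $\bK$-coinvariants of the free $\caU(\bL)$-module $(\Lambda^n\bK)^\ast\otimes\Phi$. It is thus free over $\caU(\bL/\bK)$, and $H^i(\bL,\Phi)=H^{i-n}(\bL/\bK,H^n(\bK,\Phi))=0$ for $i<\dim(\bL)$.

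Consider the class of Lie algebras all of whose subquotients satisfy \eqref{eq:star}. It is closed under subalgebras and quotients, and by Cases 2 and 3 also under directed unions and extensions. Finitely generated subquotients inherit subexponential growth, so by Cases 1 and 2 it contains the Lie algebras of subexponential growth. This proves \eqref{eq:star} in general.

The Chevalley--Eilenberg resolution gives $\hd(\bL)\leq\ccd(\bL)\leq\dim(\bL)$. If $d=\ccd(\bL)$ is finite, then $H^d(\bL,-)$ is right exact and non-zero, and hence non-zero on a free module. Thus $\ccd(\bL)=\dim(\bL)$ by \eqref{eq:star}.

Suppose that $d=\hd(\bL)$ is finite, and let $\bK$ be a finitely generated subalgebra. The $d$-th syzygy in its Chevalley--Eilenberg resolution is flat and countably presented, so it has projective dimension at most $1$ (cf.\ \cite{jensen:flat}). Hence $\dim(\bK)=\ccd(\bK)\leq d+1$. Now $\caU(\bK)$ is noetherian, and therefore $\dim(\bK)=\ccd(\bK)=\hd(\bK)\leq d$. As $\bK$ was arbitrary, $\dim(\bL)\leq d$.
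\end{proof}

Corollary~B follows at once. The proof depends on the convergence of $h_{\bS}$ near $1$, and it leaves the following open.

\begin{ques}
Does Theorem~\ref{thm:lie} hold for every Lie algebra which is amenable in the sense of \cite{bartholdi}?
\end{ques}

\subsection{Graded Lie superalgebras}
From now on Ext is graded unless stated otherwise. Each of its homogeneous components is a direct summand of the ungraded Ext, as one sees by taking homogeneous components of cochains.

In this subsection $\F$ has characteristic different from $2$, and $\bL=\coprod_{n\geq1}\bL_n$ is a graded Lie superalgebra of finite type whose parity is given by the degree. In characteristic $3$ we require $[x,[x,x]]=0$ for odd $x$. Put $\depth(\bL)=\depth(\caU(\bL))$ and $\boh(\bL)=\limsup_n\sqrt[n]{\dim(\bL_n)}$. The following is known (cf.\ \cite{fhjlt,fht:poly}).

\begin{fact}
\label{fact:depth}
Let $\depth(\bL)=m<\infty$.
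\begin{itemize}
\item[(a)] Every graded ideal has depth at most $m$.
\item[(b)] If $\bL$ is the union of an increasing sequence of graded subalgebras, then almost all of them have depth at most $m$.
\item[(c)] If $\bL=\bL_{\odd}$, then $\bL$ is finite-dimensional.
\end{itemize}
\end{fact}

\begin{proof}
For a graded subalgebra $\bK$, the graded module $\caU(\bL)$ is a product of shifts of $\caU(\bK)$. So (a) follows from the Hochschild--Serre spectral sequence. Part (b) holds since $\Ext^m(\F,\caU(\bL))$ is the graded dual of $\Tor_m(\caU(\bL)^\ast,\F)$, and Tor commutes with directed unions of algebras. In (c) the same argument gives $m=0$, because finite-dimensional exterior algebras are self-injective. An exterior algebra with non-zero socle is finite-dimensional.
\end{proof}

\begin{lem}
\label{lem:super}
Put $\bE=\bL_{\even}$. If $\boh(\bL)\leq1$ and $h_{\bL_{\odd}}=O(1+h_{\bE})$ as $t\to1$, then $\dim(\bE)\leq\depth(\bL)$.
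\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:pbw} to $\bA=\caU(\bE)$ with $\bE^{(n)}=\bE_{\leq n}$. Call an $\N_0$-graded $\caU(\bL)$-module $M$ {\it tame} if each of its elements lies in a graded $\bA$-submodule $N$ with $h_N=O((1+h_{\bE})^r)$ for some $r$. Since $\caF_n\bA\subseteq\bA_{\leq n}$, \eqref{eq:cum} and \eqref{eq:dom} show that a tame module is $c$-small over $\bA$ for all integers $0\leq c\leq\dim(\bE)$. By Theorem~\ref{thm:van},
\[
\Ext^i_{\caU(\bL)}(\caU(\bL)\otimes_{\bA}M,\caU(\bL))=\Ext^i_{\bA}(M,\caU(\bL))=0\qquad\text{for }i<\dim(\bE).
\]
The module $\caU(\bL)\otimes_{\bA}M$ is tame, because it is the union of the images of the $\bA$-modules $\coprod_{j\leq r}(\bL_{\odd})^{\otimes j}\otimes N$, with $N$ as above. Hence the kernel of $\caU(\bL)\otimes_{\bA}M\to M$ is tame. By induction on $i$, $\Ext^i_{\caU(\bL)}(M,\caU(\bL))=0$ for all tame $M$ and all $i<\dim(\bE)$. Now take $M=\F$.
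\end{proof}

The reduction to odd generators in the next proof is taken from \cite[Proof of Prop.~5]{fht:poly}.

\begin{thm}
\label{thm:super}
Suppose that $\depth(\bL)=m<\infty$, and that $\boh(\bK)\leq1$ for every finitely generated graded subalgebra $\bK$. Then $\bL$ is finite-dimensional.
\end{thm}

\begin{proof}
The ideal $\bJ=\bL_{\odd}+[\bL_{\odd},\bL_{\odd}]$ has depth at most $m$. Let $\bK$ be generated by a homogeneous basis $y_1,\ldots,y_r$ of $(\bL_{\odd})_{\leq n}$. These subalgebras exhaust $\bJ$, so $\depth(\bK)\leq m$ for large $n$. The kernel of the map $\bK_{\odd}\to(\bK_{\even})^r$, $y\mapsto([y_i,y])_i$, is central in $\bK$. By Fact~\ref{fact:depth}(a) and (c) it is finite-dimensional. Thus Lemma~\ref{lem:super} applies to $\bK$, and letting $n$ grow we get $\dim(\bJ_{\even})\leq m$.

For large $n$ the ideal $\bJ_{\geq n}$ is therefore odd, and hence finite-dimensional. So $\dim(\bL_{\odd})<\infty$. Now Lemma~\ref{lem:super} applies to the subalgebra generated by $\bL_{\leq n}$, and Fact~\ref{fact:depth}(b) gives $\dim(\bL_{\even})\leq m$.
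\end{proof}

\section{Hopf algebras of finite depth}

In \S\ref{ss:trunc}--\S\ref{ss:bound} the field $\F$ is algebraically closed of characteristic $p>0$, and $m\in\N_0$ is fixed. For a graded module $M$ put $\tau_dM=M/M_{>d}$. We write $\Ext^i(X,M)_\nu$ for the component represented by cochains which raise degrees by $\nu$. Two observations will be used repeatedly.

\begin{fact}
\label{fact:zero}
\textup{(a)} Let $X$ be an $\N_0$-graded module over a connected algebra. If a map $M\to M'$ of graded modules vanishes in all degrees $\geq0$, then $\Ext^i(X,M)_\nu\to\Ext^i(X,M')_\nu$ is zero for all $i$ and all $\nu\geq0$.

\noindent\textup{(b)} A composite of $i+1$ morphisms of first quadrant spectral sequences, each of which is zero on $E_2$ in total degree $i$, is zero on the abutment in degree $i$.
\end{fact}

Indeed, in (a) the module $X$ has an $\N_0$-graded free resolution, and in (b) each morphism raises the filtration of the abutment by one step.

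\subsection{Truncated polynomial algebras}
\label{ss:trunc}
A {\it truncated polynomial algebra} is a connected graded commutative algebra of finite type which is a tensor product of algebras $\F[x]/(x^p)$ and, for odd $p$, of exterior algebras on one variable of odd degree. Its homogeneous elements of positive degree satisfy $f^p=0$.

Let $n\geq1$, $s>0$ and $t=e^{-s}$. Let $\bS$ now be a truncated polynomial algebra whose variables have degree greater than $n$. Let $x_1,\ldots,x_l$ be the variables of degree at most $2n$, and put $W=\sum_{i\leq l}t^{\deg x_i}$. Let $X$ be an $\N_0$-graded $\bS$-module of finite type. Throughout this subsection we assume that $K$ is an integer satisfying
\begin{equation}
\label{eq:K}
K\geq5(m+1)p,\qquad n\leq e^K,\qquad ns\leq K,\qquad h_X(t)\leq e^K,\qquad W\geq K^{14}.
\end{equation}

The next lemma is in the spirit of the principle that forms of high strength behave like variables (cf.\ \cite{ah}). The maximization in its first step is the ``spread'' device from the theory of sunflowers (cf.\ \cite{alwz}).

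\begin{lem}
\label{lem:f}
There is a homogeneous $f\in\bS$ of even degree $\delta$, with $2Kn<\delta\leq4K^4n$, such that $fX_{\leq Kn}=0$ and such that all homogeneous $v\in\bS_{\leq K^5n}$ satisfy
\begin{equation}
\label{eq:exact}
fv=0\ \Rightarrow\ v\in f^{p-1}\bS,\qquad\qquad f^{p-1}v=0\ \Rightarrow\ v\in f\bS.
\end{equation}
\end{lem}

\begin{proof}
Let $I$ be the ideal annihilating $X_{\leq Kn}$. Put $J=K^3$ and $\kappa=K^{10}$.

\noindent{\bf Step 1:} {\it Elements of $I$ avoiding given variables.}
Let $a(j,b)$ be the number of squarefree monomials in $x_1,\ldots,x_l$ of length $j$ and degree $b$. Since $t^{\deg x_i}\leq1$,
\[
\textstyle\sum_ba(J,b)t^b\geq(W-J)^J/J!\geq((W-J)/J)^J\geq(e\kappa)^J.
\]
The sum has at most $Jn$ non-zero terms. Choose $(j,b)$ with $0\leq j\leq J$ so that $a(j,b)t^b\kappa^{-j}$ is maximal, and put $a=a(j,b)$. Then
\[
at^b\kappa^{-j}\geq e^J/(Jn)>2\exp(2K^2+2K).
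\]
In particular $j\geq1$, and so $n<b\leq2K^3n$. The space of linear maps $X_{\leq Kn}\to X$ of degree $b$ has dimension
\begin{equation}
\label{eq:count}
\sum_{i\leq Kn}\dim(X_i)\dim(X_{i+b})\leq t^{-2Kn-b}h_X(t)^2\leq t^{-b}\exp(2K^2+2K)<a/2.
\end{equation}
By maximality, each $x_i$ occurs in at most $a(j-1,b-\deg x_i)\leq a/\kappa$ of the $a$ monomials. So, given any set of at most $\kappa/2$ variables, at least $a/2$ of these monomials avoid it. By \eqref{eq:count}, a non-zero linear combination of them lies in $I$.

\noindent{\bf Step 2:} {\it A degeneration.}
Give $x_i$ the weight $2^i$, so that distinct squarefree monomials have distinct weights. Put $r=2(p-1)K^6$, and note that $rJ\leq\kappa/2$. By Step~1 we can successively choose $g_1,\ldots,g_r\in I$ of degree $b$ whose monomials $\mu_1,\ldots,\mu_r$ of least weight are squarefree and involve pairwise disjoint sets of variables. Normalize $g_k$ so that $\mu_k$ has coefficient $1$, and let $\omega_k$ be the weight of $\mu_k$.

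For $z\in\F^\times$ let $\theta_z$ be the automorphism of $\bS$ which multiplies $x_i$ by $z^{2^i}$ for $i\leq l$ and fixes the other variables. Then $g_k(z)=z^{-\omega_k}\theta_z(g_k)$ is a polynomial in $z$, and $g_k(0)=\mu_k$. Divide the $g_k(z)$ into $(p-1)K^5$ groups of size $2K$, take the product of each group, and let $f(z)$ be the sum of these products. Its degree $\delta=2Kb$ is even and lies in the required range. For $z\neq0$ one has $\theta_z^{-1}(f(z))\in I$.

Since $f(z)^p=0$, condition \eqref{eq:exact} for $f(z)$ asserts the exactness of finitely many three-term complexes of finite-dimensional spaces. This is a Zariski open condition on $z$. If it holds at $z=0$, it thus holds at some $z\neq0$, and $f=\theta_z^{-1}(f(z))$ has the required properties.

\noindent{\bf Step 3:} {\it The case $z=0$.}
Write $f(0)=\varphi_1+\cdots+\varphi_{K^5}$, where each $\varphi_k$ is a sum of $p-1$ of the products. These products are central monomials in disjoint variables, and $(p-1)!\neq0$ in $\F$. Hence $\varphi_k^{p-1}\neq0$. Decompose $\bS=\bS^{[1]}\otimes\cdots\otimes\bS^{[K^5]}\otimes\bS'$, where $\bS^{[k]}$ is generated by the variables in $\varphi_k$.

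Consider the Hopf algebra $\bB=\F[y]/(y^p)$, with $y$ primitive of degree $\delta$. Let $y$ act on $\bS^{[k]}$ by $\varphi_k$ and on $\bS'$ by zero. It then acts on the tensor product $\bS$ by $f(0)$. The submodule $\bB\cdot1$ of $\bS^{[k]}$ is free, hence injective, and so it has a graded complement $T_k$. This complement lies in degrees greater than $n$. The tensor product of a free $\bB$-module with any module is free. Thus $\bS$ is the direct sum of a free $\bB$-module and of $T_1\otimes\cdots\otimes T_{K^5}\otimes\bS'$, which lies in degrees greater than $K^5n$. This proves \eqref{eq:exact} for $f(0)$.
\end{proof}

\begin{prop}
\label{prop:trunc}
Let $\Phi$ be a graded free $\bS$-module lying in degrees $\geq-n$. Then
\[
\Ext^i_{\bS}(X,\tau_{K^5n}\Phi)_\nu\longrightarrow\Ext^i_{\bS}(X,\tau_{Kn}\Phi)_\nu
\]
is zero for all $i\leq m$ and $\nu\geq0$.
\end{prop}

\begin{proof}
Choose $f$ as in Lemma~\ref{lem:f}, and put $\bar\bS=\bS/f\bS$ and $X'=\bS X_{\leq Kn}$. Since $X/X'$ lies in degrees greater than $Kn$, one has $\Ext^i_{\bS}(X/X',\tau_{Kn}\Phi)_\nu=0$ for $\nu\geq0$. It therefore suffices to prove the assertion for $X'$, which is an $\bar\bS$-module. Put $d_r=Kn+rp\delta$ and $M^r=\tau_{d_r}\Phi$ for $0\leq r\leq m+1$. By \eqref{eq:K}, $d_{m+1}+n\leq K^5n$.

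Consider the complex $\cdots\to\bS\to\bS\to\bS$ of suitably shifted free modules whose differentials are, from the right, $f,f^{p-1},f,\ldots$\,. Its zeroth homology is $\bar\bS$. By \eqref{eq:exact}, its higher homology lies in degrees greater than $K^5n$. Fact~\ref{fact:tools}(b) thus identifies $\Ext^\bullet_{\bS}(\bar\bS,M^r)_\nu$, for $\nu\geq0$, with the cohomology of
\[
M^r_\nu\xrightarrow{\ f\ }M^r_{\nu+\delta}\xrightarrow{f^{p-1}}M^r_{\nu+p\delta}\xrightarrow{\ f\ }\cdots.
\]

Let $v\in\Phi$ be a homogeneous element which represents a $q$-cocycle for $M^{r+1}$ and has non-zero image in $M^r$. Then $\deg v\leq d_r$, so the cocycle equation $fv=0$ or $f^{p-1}v=0$ holds in $\Phi$ itself. The coordinates of $v$ have degree at most $d_r+n$. By \eqref{eq:exact}, $v\in f^{p-1}\Phi$ or $v\in f\Phi$, respectively. If $q>0$, this says that $v$ is a coboundary. If $q=r=0$, it gives $\deg v\geq\delta-n>d_0$, a contradiction. Hence
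\[
\Ext^q_{\bS}(\bar\bS,M^{r+1})\longrightarrow\Ext^q_{\bS}(\bar\bS,M^r)
\]
vanishes in all degrees $\geq0$ whenever $q>0$ or $r=0$.

Now use the change of rings spectral sequence (cf.\ \cite[Chap.~XVI]{ce})
\[
E_2^{a,q}=\Ext^a_{\bar\bS}\big(X',\Ext^q_{\bS}(\bar\bS,M^r)\big)_\nu\Rightarrow\Ext^{a+q}_{\bS}(X',M^r)_\nu.
\]
By Fact~\ref{fact:zero}(a), each of the $m$ maps $M^{m+1}\to\cdots\to M^1$ is zero on $E_2^{a,q}$ for $q>0$. Their composite therefore sends $\Ext^i$, $i\leq m$, into the last step $E_\infty^{i,0}$ of the filtration. The map $M^1\to M^0$ is zero on this step. The map in the statement factors through the one induced by $M^{m+1}\to M^0$, so it is zero.
\end{proof}

\subsection{Highly connected Hopf subalgebras}
Let $\bG$ be a Hopf algebra, and let $\ell_i$ be the dimension of its space of primitive elements of degree $i$. The dual algebra $\bG^\ast$ is graded commutative and is minimally generated by $\ell_i$ elements of each degree $i$. Thus
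\begin{equation}
\label{eq:gen}
h_{\bG}(t)\leq\textstyle\prod_{i\geq1}(1-t^i)^{-\ell_i}.
\end{equation}
We use two results from \cite{mm}. First, $\bG$ is a free module over each Hopf subalgebra. Second, the dual of a primitively generated Hopf algebra is graded commutative with vanishing $p$-th powers in positive degrees, so by Borel's structure theorem it is a truncated polynomial algebra (cf.\ \cite[\S4, \S7]{mm}).

\begin{lem}
\label{lem:sub}
For $n\geq1$ there are normal Hopf subalgebras $\bN'\subseteq\bN$ of $\bG$ with the following properties.
\begin{itemize}
\item[(a)] $\bN'_i=0$ for $0<i\leq2n$.
\item[(b)] $\bS=\bN\hq\bN'$ is a truncated polynomial algebra. It has no variables of degree $\leq n$, and it has $\ell_i$ variables of degree $i$ for $n<i\leq2n$.
\item[(c)] $X^q=\Tor_q^{\bN'}(\F,\F)$ satisfies $h_{X^q}(t)\leq(1+\log_2h_{\bG}(t))^q$.
\end{itemize}
\end{lem}

\begin{proof}
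The elements of degree at most $n$ generate a subalgebra $\bR(n)$ of $\bG^\ast$ which is closed under the coproduct. Put $\bN=(\bG^\ast\hq\bR(n))^\ast$ and $\bN'=(\bG^\ast\hq\bR(2n))^\ast$. These are Hopf kernels, hence normal, and (a) is clear. The dual of $\bS$ is the subalgebra of $\bN^\ast$ generated by the spaces $\bN^\ast_i$ with $n<i\leq2n$. For degree reasons, $\bN_i^\ast$ consists of primitive elements and is the space of indecomposables of $\bG^\ast$ in degree $i$. This gives (b).

For (c), give $\bN'$ the algebra filtration dual to the filtration of $(\bN')^\ast$ by powers of the augmentation ideal. The dual of $\gr\bN'$ is primitively generated, so $\gr\bN'$ is a truncated polynomial algebra. Let $w_1,w_2,\ldots$ be the degrees of its variables. By the K\"unneth formula, $\Tor_q^{\gr\bN'}(\F,\F)$ has a basis indexed by the multisets of $q$ variables, and the degree of a basis element is at least the sum of the corresponding $w_i$. Filtering the bar construction, one obtains $h_{X^q}(t)\leq(\sum_it^{w_i})^q$. Since $u\leq\log_2(1+u)$ on $[0,1]$,
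\[
\textstyle\sum_it^{w_i}\leq\log_2\prod_i(1+t^{w_i})\leq\log_2h_{\bN'}(t)\leq\log_2h_{\bG}(t).\qedhere
\]
\end{proof}

\subsection{A bound for the Hilbert series}
\label{ss:bound}
As in \cite{fht:poly}, we study the homology of a highly connected normal subalgebra as a module over a quotient.

\begin{prop}
\label{prop:bound}
Let $\bG$ be a Hopf algebra such that $h_{\bG}$ is finite on $(0,1)$. Let $n_0\geq1$, and let $M$ be a graded free $\bG$-module lying in degrees $\geq-n_0$ such that
\begin{equation}
\label{eq:detect}
\Ext^m_{\bG}(\F,M)_0\longrightarrow\Ext^m_{\bG}(\F,\tau_{n_0}M)_0
\end{equation}
is non-zero. Then there is a constant $C$, depending only on $p$, $m$, $n_0$ and $\dim(\bG_{\leq n_0})$, such that
\[
\log h_{\bG}(e^{-s})\leq C\,(1+\log(1/s))^C\qquad\text{for }0<s\leq1.
\]
\end{prop}

\begin{proof}
Put $H(s)=1+\log_2h_{\bG}(e^{-s})$, $R=(m+1)^2$ and $\gamma=14\cdot5^R$. The constants $C_1,C_2,\ldots$ depend only on the data listed in the statement.

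\noindent{\bf Step 1:} {\it For $n\geq n_0$ and $0<s\leq1$ one has}
\begin{equation}
\label{eq:window}
W=\textstyle\sum_{n<i\leq2n}\ell_ie^{-is}\leq C_1\big(1+ns+\log(1/s)+\log H(s)\big)^\gamma.
\end{equation}
Put $K=\lceil5(m+1)p+ns+\log(1/s)+m\log H(s)\rceil$. It suffices to show that $W<K^\gamma$, so suppose the contrary. Take $\bN$, $\bN'$, $\bS$ and $X^q$ from Lemma~\ref{lem:sub}, and put $K_r=K^{5^r}$. Since $\log n\leq ns+\log(1/s)$, condition \eqref{eq:K} holds for $K_r$ and $X^q$ whenever $r\leq R$ and $q\leq m$.

The quotient $\Phi=M/(\bN')^+M$ is a $\bG$-module. It is free over $\bS$ and lies in degrees $\geq-n$. Put $\Phi^r=\tau_{K_rn}\Phi$. There are natural spectral sequences
\begin{align}
\Ext^a_{\bS}(X^q,\Phi^r)&\Rightarrow\Ext^{a+q}_{\bN}(\F,\Phi^r),\label{eq:ss1}\\
\Ext^a_{\bG\hq\bN}\big(\F,\Ext^q_{\bN}(\F,\Phi^r)\big)&\Rightarrow\Ext^{a+q}_{\bG}(\F,\Phi^r).\label{eq:ss2}
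\end{align}
The first is Fact~\ref{fact:tools}(b) for the complex $\bS\otimes_{\bN}P_\bullet=\F\otimes_{\bN'}P_\bullet$, where $P_\bullet$ is a free $\bN$-resolution of $\F$. The second is that of Hochschild and Serre.

By Proposition~\ref{prop:trunc}, each map $\Phi^{r+1}\to\Phi^r$, $r<R$, is zero on the $E_2$-term of \eqref{eq:ss1} for $a+q\leq m$ and $\nu\geq0$. By Fact~\ref{fact:zero}(b), the composite of $m+1$ consecutive maps is zero on $\Ext^q_{\bN}(\F,-)_\nu$ for $q\leq m$ and $\nu\geq0$. Applying both parts of Fact~\ref{fact:zero} to \eqref{eq:ss2}, we find that $\Phi^R\to\Phi^0$ is zero on $\Ext^m_{\bG}(\F,-)_0$.

However, $(\bN')^+M$ lies in degrees greater than $2n-n_0\geq n_0$. So the projection $M\to\tau_{n_0}M$ factors through $\Phi^R\to\Phi^0$. This contradicts the hypothesis on \eqref{eq:detect}.

\noindent{\bf Step 2:} {\it Summation.}
Let $0<s'<s\leq1$, and put
\[
\eta=(s-s')/s,\qquad D=1/\eta+\log(1/s')+\log H(s').
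\]
For $n=2^jn_0$ put $y_j=n(s-s')$. Then $ns'\leq y_j/\eta$, and \eqref{eq:window} at $s'$ yields
\[
\textstyle\sum_{n<i\leq2n}\ell_ie^{-is}\leq e^{-y_j}\sum_{n<i\leq2n}\ell_ie^{-is'}\leq C_1e^{-y_j}(1+y_j)^\gamma D^\gamma.
\]
At most $1+\log_2(1/(s\eta))\leq2D$ indices $j\geq0$ satisfy $y_j\leq1$. As $y_{j+1}=2y_j$, the sum of $e^{-y_j}(1+y_j)^\gamma$ over the other indices is bounded in terms of $\gamma$. Adding the terms with $i\leq n_0$, we get $\sum_i\ell_ie^{-is}\leq C_2D^{\gamma+1}$.

The function $-\log(1-u)/u$ increases on $(0,1)$, and its value at $u=e^{-s}$ is at most $e\log(2/s)\leq eD$. Hence \eqref{eq:gen} gives
\begin{equation}
\label{eq:rec}
H(s)\leq C_3D^{\gamma+2}.
\end{equation}

\noindent{\bf Step 3:} {\it Iteration.}
We finish with a standard absorption argument. Put $\psi=H^{1/(\gamma+2)}$. On $[1,\infty)$, any fixed multiple of $\log x$ is at most $x/4$ plus a constant. So \eqref{eq:rec} implies
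\[
\psi(s)\leq C_4\big(1/\eta+\log(1/s')\big)+\psi(s')/4.
\]
Fix $s$, and apply this to consecutive terms of the sequence $s_r=s(1+2^{-r})/2$, $r\geq0$. For the pair $(s_r,s_{r+1})$ one has $1/\eta\leq2^{r+2}$. Since $\psi(s_r)\leq\psi(s/2)<\infty$, the remainder $4^{-r}\psi(s_r)$ tends to $0$. Thus
\[
\psi(s)\leq C_4\textstyle\sum_{r\geq0}4^{-r}\big(2^{r+2}+\log(2/s)\big)\leq C_5(1+\log(1/s)),
\]
which proves the proposition.
\end{proof}

\subsection{The dichotomy}
\label{ss:dich}
The constant in Proposition~\ref{prop:bound} is uniform, which allows us to pass to finitely generated subalgebras.

\begin{thm}
\label{thm:gap}
Let $\bG$ be a Hopf algebra of finite depth over any field of characteristic $p>0$. Suppose that the Hilbert series of every finitely generated Hopf subalgebra is finite on $(0,1)$. Then $\log\dim(\bG_{\leq n})=O((\log n)^C)$ for some $C$.
\end{thm}

\begin{proof}
The group $\Ext^i_{\bG}(\F,\bG)$ is the graded dual of $\Tor_i^{\bG}(\bG^\ast,\F)$. So the depth is unchanged by extension of scalars. The Hilbert series of $\bG$, and of the Hopf subalgebras $\bG(r)$ generated by $\bG_{\leq r}$, are unchanged as well. We may thus assume that $\F$ is algebraically closed.

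Let $m=\depth(\bG)$, and let $M$ be a shift of $\bG$ with $\Ext^m_{\bG}(\F,M)_0\neq0$. The complex of normalized bar cochains of degree $0$ with values in $M$ is the inverse limit of those with values in $\tau_dM$. The latter are finite-dimensional, so
$\Ext^m_{\bG}(\F,M)_0=\varprojlim_d\Ext^m_{\bG}(\F,\tau_dM)_0$.
Hence there is $n_0\geq1$ such that $M$ lies in degrees $\geq-n_0$ and \eqref{eq:detect} is non-zero.

Let $r\geq n_0$. The complexes of bar cochains of degree $0$ with values in $\tau_{n_0}M$ are the same for $\bG$ and for $\bG(r)$. So \eqref{eq:detect} is non-zero for $\bG(r)$ too. Moreover, $M$ is free over $\bG(r)$. Proposition~\ref{prop:bound} applies to $\bG(r)$ with a constant independent of $r$, and letting $r\to\infty$ gives the same bound for $h_{\bG}$. Finally, $\dim(\bG_{\leq n})\leq e\cdot h_{\bG}(e^{-1/n})$.
\end{proof}

To pass from this bound to a polynomial one we use the following result (cf.\ \cite{fht:ell2}).

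\begin{thm}[F\'elix, Halperin, Thomas]
\label{thm:fht}
Let $\bG$ be a Hopf algebra of finite depth over $\F_p$. Then either $\dim(\bG_{\leq n})$ is bounded by a polynomial in $n$, or $\dim(\bG_{\leq n})\geq\beta^{\sqrt n}$ for some $\beta>1$ and all large $n$.
\end{thm}

\begin{proof}[Proof of Theorem C]
Suppose first that $\bG$ has a finitely generated graded subalgebra $\bA$ whose Hilbert series diverges somewhere in $(0,1)$. Choose $r\geq1$ such that $V=\bA_{\leq r}$ generates $\bA$. Then $\bA_{\leq n}\subseteq V^n\subseteq\bA_{\leq rn}$. The sequence $\dim(V^n)$ is submultiplicative, so
\[
\alpha=\textstyle\inf_n\sqrt[n]{\dim(V^n)}=\lim_n\sqrt[n]{\dim(V^n)}>1.
\]
Hence $\dim(\bG_{\leq n})\geq\alpha^{\lfloor n/r\rfloor}$, and the second alternative holds.

Suppose that there is no such subalgebra. In characteristic $0$ one has $\bG=\caU(\bL)$, where $\bL$ is the Lie superalgebra of primitive elements (cf.\ \cite[\S5]{mm}). By Theorem~\ref{thm:super}, $\bL$ is finite-dimensional, so $\bG$ has polynomial growth. Over $\F_p$, Theorem~\ref{thm:gap} excludes the second alternative of Theorem~\ref{thm:fht}, and again $\bG$ has polynomial growth.
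\end{proof}

\begin{proof}[Proof of Corollary D]
The Pontryagin algebra $\bG=H_\bullet(\Omega X;\F_p)$ is a connected cocommutative Hopf algebra of finite type. By \cite[Thm.~A]{fhlt}, its depth is at most the Lusternik--Schnirelmann category of $X$, which is finite. Hence Theorem~C applies.
\end{proof}

The same proof works for every simply connected CW complex of finite category whose mod $p$ homology is of finite type.

\begin{thebibliography}{99}

\bibitem{alwz}
R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. (2) \textbf{194} (2021), 795--815.

\bibitem{ah}
T.~Ananyan and M.~Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020), 291--309.

\bibitem{bartholdi}
L.~Bartholdi, \emph{Amenability of Lie, group and Hopf algebras}, preprint (2026), arXiv:2609.10373.

\bibitem{bjork}
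J.-E.~Bj\"ork, \emph{Rings of differential operators}, North-Holland, Amsterdam, 1979.

\bibitem{bh}
W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, revised ed., Cambridge Univ. Press, 1998.

\bibitem{ce}
H.~Cartan and S.~Eilenberg, \emph{Homological algebra}, Princeton Univ. Press, 1956.

\bibitem{et}
P.~C.~Eklof and J.~Trlifaj, \emph{How to make Ext vanish}, Bull. London Math. Soc. \textbf{33} (2001), 41--51.

\bibitem{fhjlt}
Y.~F\'elix, S.~Halperin, C.~Jacobsson, C.~L\"ofwall, and J.-C.~Thomas, \emph{The radical of the homotopy Lie algebra}, Amer. J. Math. \textbf{110} (1988), 301--322.

\bibitem{fhlt}
Y.~F\'elix, S.~Halperin, J.-M.~Lemaire, and J.-C.~Thomas, \emph{Mod $p$ loop space homology}, Invent. Math. \textbf{95} (1989), 247--262.

\bibitem{fht:ihes}
Y.~F\'elix, S.~Halperin, and J.-C.~Thomas, \emph{The homotopy Lie algebra for finite complexes}, Publ. Math. IH\'ES \textbf{56} (1982), 179--202.

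\bibitem{fht:ell2}
\bysame, \emph{Elliptic spaces II}, Enseign. Math. (2) \textbf{39} (1993), 25--32.

\bibitem{fht:poly}
\bysame, \emph{Graded Lie algebras with finite polydepth}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003), 793--804; numbering as in arXiv:math/0302140.

\bibitem{fht:gldim}
\bysame, \emph{Exponential growth of Lie algebras of finite global dimension}, Proc. Amer. Math. Soc. \textbf{135} (2007), 1575--1578.

\bibitem{jensen:flat}
C.~U.~Jensen, \emph{On homological dimensions of rings with countably generated ideals}, Math. Scand. \textbf{18} (1966), 97--105.

\bibitem{jensen}
\bysame, \emph{Les foncteurs d\'eriv\'es de $\varprojlim$ et leurs applications en th\'eorie des modules}, Lecture Notes in Math., vol.~254, Springer, 1972.

\bibitem{mm}
J.~W.~Milnor and J.~C.~Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) \textbf{81} (1965), 211--264.

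\bibitem{pp}
G.~P.~Paternain and J.~Petean, \emph{Minimal entropy and collapsing with curvature bounded from below}, Invent. Math. \textbf{151} (2003), 415--450.

\bibitem{smith}
M.~K.~Smith, \emph{Universal enveloping algebras with subexponential but not polynomially bounded growth}, Proc. Amer. Math. Soc. \textbf{60} (1976), 22--24.

\bibitem{weigel}
Th.~Weigel, \emph{Graded Lie algebras of type FP}, Israel J. Math. \textbf{205} (2015), 185--209; arXiv:1305.6118.

\end{thebibliography}

\end{document}
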